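\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}

\title{Decay and modified scattering for the Maxwell--Schr\"{o}dinger system in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\les}{\lesssim}
\newcommand{\dd}{\,d}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\lb}{\label}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ov}{\overline}
\newcommand{\Af}{A^{\mathrm f}}
\newcommand{\Ar}{A^{\mathrm r}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
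\newtheorem{assumption}{Assumption}

\begin{document}
\begin{abstract}
We prove that Schr\"{o}dinger's equation keeps the free decay rate $t^{-3/2}$ when its magnetic and electric potentials are those of the dynamical Maxwell field coupled to it. The initial data are smooth and localized. The electromagnetic field may be arbitrarily large, and the wave function is either small or sufficiently spread out and outgoing.

We also determine the asymptotics of these solutions. The wave function scatters after an explicit logarithmic phase correction, and the outgoing radiation obeys the soft photon law. The magnetic potential decays like $t^{-1}\log t$, and the logarithm cannot be removed.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
\subsection{Setup}

A charged quantum particle in $\R^3$ evolves under the Hamiltonian $\frac12(-i\nabla-A)^2+\phi$. Beceanu and Kwon \cite{BecKwo} showed that the free decay rate $t^{-3/2}$ survives a large magnetic potential $A$ that is prescribed, independent of time, and short-range.

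The full electromagnetic field has none of these three properties, since it is a wave driven by the particle itself. In the Coulomb gauge, particle and field solve the Maxwell--Schr\"{o}dinger system
\be\lb{ms}
\begin{aligned}
i\partial_t u &= \tfrac12(-i\nabla-A)^2u+\phi u, & \phi&=(-\Delta)^{-1}|u|^2,\\
(\partial_t^2-\Delta)A&=\PP j,\quad \Div A=0, & j&=\im(\ov u\nabla u)-A|u|^2.
\end{aligned}
\ee
Here $\PP$ is the projection onto divergence-free vector fields. The electric and magnetic fields are $E=-\partial_tA-\nabla\phi$ and $B=\curl A$.

Nakamura and Wada \cite{NakWad} proved that, for each integer $n\geq2$, data $(u,A,\partial_tA)\in H^n\times H^n\times H^{n-1}$, with $A$ and $\partial_tA$ real and divergence-free, give rise to a unique global solution, continuous in time with values in the same space. Throughout the paper the data are \emph{smooth}: $u$ is a Schwartz function, while $A$ and $\partial_tA$ are real, divergence-free, and belong to every $H^n$. This assumption is only qualitative.

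Our subject is the behavior of these global solutions as $t\to\infty$.

\subsection{Main results}

Let $N$ be a large even integer, an absolute constant fixed in Section \ref{notations}, and let
$$
\|f\|_\Sigma=\|f\|_{H^N}+\|\la x\ra^Nf\|_{2}.
$$
For some $\sigma>0$ and $M\geq1$, the data for the field are assumed to obey the short-range condition
\be\lb{sym}
|\partial^\alpha A_0(x)|+\la x\ra|\partial^\alpha A_1(x)|\leq M\la x\ra^{-1-\sigma-|\alpha|},\qquad|\alpha|\leq N.
\ee
The system is invariant under time translations, and it is convenient to start at $t=1$.

\begin{theorem}[Decay]\lb{thm1}
For all $\sigma>0$ and $M\geq1$ there exist $\epsilon_0>0$ and $C$ with the following property. Let $(u,A)$ solve (\ref{ms}) with smooth data $(u,A,\partial_tA)(1)=(u_0,A_0,A_1)$ that satisfy (\ref{sym}) and $\epsilon:=\|u_0\|_\Sigma\leq\epsilon_0$. Then for $t\geq1$
\be\lb{decay}
\|u(t)\|_\infty\leq\frac{C\epsilon}{t^{3/2}},\qquad\|E(t)\|_\infty+\|B(t)\|_\infty\leq\frac Ct,\qquad\|A(t)\|_\infty\leq\frac{C\log 2t}t.
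\ee
\end{theorem}

There is no restriction on $M$. If the particle is given charge $e$ instead of $1$, then $(eu,eA)$ solves (\ref{ms}). Thus Theorem \ref{thm1} covers any smooth data satisfying (\ref{sym}) once the coupling is weak enough.

The proof also applies to wave functions of any mass and energy, if they are sufficiently spread out and outgoing. For $t_*\geq1$ consider the data
\be\lb{data}
u(t_*,x)=\frac{e^{i|x|^2/2t_*}}{(it_*)^{3/2}}\,w_*\Big(\frac x{t_*}\Big),\qquad A(t_*,x)=\frac1{t_*}A_0\Big(\frac x{t_*}\Big),\qquad\partial_tA(t_*,x)=\frac1{t_*^2}A_1\Big(\frac x{t_*}\Big).
\ee

\begin{theorem}[Large charge]\lb{thm2}
For all $\sigma>0$ and $M\geq1$ there exist $T_0$ and $C$ with the following property. If $t_*\geq T_0$ and the smooth data (\ref{data}) satisfy (\ref{sym}) and $\epsilon:=\|w_*\|_\Sigma\leq M$, then (\ref{decay}) holds for $t\geq t_*$.
\end{theorem}

\begin{theorem}[Modified scattering]\lb{thm3}
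Let $(u,A)$ be as in Theorem \ref{thm1} or Theorem \ref{thm2}. There exist $\gamma=\gamma(\sigma)>0$ and $w_+\in L^2\cap L^\infty$, with $\|w_+\|_2=\|u\|_2$, for which the following holds. Let $\rho_+=|w_+|^2$ and
\be\lb{aplus}
a_+=\int_0^1\frac{\sin((1-s)|\nabla|)}{|\nabla|}\,\PP\Big[\frac x{s^4}\,\rho_+\Big(\frac xs\Big)\Big]\dd s,\qquad V_+=(-\Delta)^{-1}\rho_+-x\cdot a_+.
\ee
Then $V_+$ is bounded and
$$
u(t,x)=(it)^{-3/2}\exp\Big(\frac{i|x|^2}{2t}-iV_+\Big(\frac xt\Big)\log t\Big)\Big[w_+\Big(\frac xt\Big)+r\Big(t,\frac xt\Big)\Big],\qquad\|r(t)\|_{L^2\cap L^\infty}\les\epsilon t^{-\gamma}.
$$
Furthermore, there is a finite-energy solution $A_+$ of the free wave equation such that
\be\lb{aconv}
\|tA(t,t\,\cdot)-a_+\|_4+\|\nabla_{t,x}(A-A_+)(t)\|_2\les t^{-\gamma}.
\ee
The constants depend only on $\sigma$, $M$, and the initial time.
\end{theorem}

In particular, $t^{3/2}\|u(t)\|_\infty$ has a positive limit unless $u=0$. The last result describes the low frequencies of the outgoing radiation and shows that the bound on $A$ is optimal too. The amplitude
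$$
\alpha_+(\xi)=e^{it|\xi|}\big(|\xi|\widehat A_+(t,\xi)+i\partial_t\widehat A_+(t,\xi)\big)
$$
does not depend on $t$.

\begin{theorem}[Infrared behavior]\lb{thm4}
In the setting of Theorem \ref{thm3}, uniformly in $\omega\in S^2$,
\be\lb{soft}
\lim_{k\to0^+}k\,\alpha_+(k\omega)=\mc I(\omega):=-\int_{\R^3}\frac{v-(v\cdot\omega)\omega}{1-v\cdot\omega+i0}\,\rho_+(v)\dd v.
\ee
If $\im\mc I\not\equiv0$, then $\|A(t)\|_\infty\geq c\,t^{-1}\log t$ for some $c>0$ and all large $t$. This occurs for some arbitrarily small $u_0$, with $A_0=A_1=0$.
\end{theorem}

The function $\mc I$ is the soft photon factor of electrodynamics \cite{BloNor}, \cite{Wei}, averaged over the outgoing velocities. Whenever $\mc I\not\equiv0$, the photon number $\int|\alpha_+|^2|\xi|^{-1}\dd\xi$ is infinite, although the radiated energy is finite.

The bound (\ref{decay}) is for data in a weighted Sobolev space, rather than in $L^1$ as in the linear theorem of \cite{BecKwo}, and we make no attempt to minimize $N$. Static external potentials are not included. The behavior of general solutions with large charge remains open.

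\subsection{The light cone}

Schr\"{o}dinger waves travel at every speed, including the speed of light. Some charge therefore stays next to the light cone forever, and some overtakes it and emits Cherenkov radiation. This is the origin of the imaginary part in (\ref{soft}). It produces a logarithmic singularity of $a_+$ on the sphere $|v|=1$, where $v=x/t$.

This singularity is the main obstacle. The usual route to sharp decay is to bound the profile of $u$, as a function of $v$, in $H^s$ for some $s>3/2$, with very slow growth in time. However, the effective potential $V$ acting on the profile is expected to behave like $(1-|v|)\log|1-|v||$, which just fails to be in $H^{3/2}$. Accordingly, our $L^2$ bound for $V$ at frequency $\lambda$ is exactly $\lambda^{-3/2}$.

The proof has three steps.

First, the continuity equation freezes the charge density at frequency $\nu$ after time $\nu^2$. Hence the current has almost $3/2$ derivatives uniformly in time, even though the profile does not. This gives sharp bounds for the field (Propositions \ref{current} and \ref{field}).

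Second, we measure two derivatives of the profile using a Hamiltonian that contains the magnetic potential and the singular part of $V$. These terms are then differentiated only along the rays $x=tv$, which never cross the light cone. The $H^2$ norm grows only slightly faster than $t^{1/4}$ (Proposition \ref{h2}).

Third, we bound each frequency $\lambda$ of the profile in $L^\infty$. The $H^2$ estimate suffices until a time somewhat smaller than $\lambda^2$. After that time so little dispersion remains that one can work directly in $L^\infty$, where $V$ has regularity to spare (Proposition \ref{linf}).

Each step improves the assumed bounds by a power of $t$ instead of a small constant. This is why large fields are allowed.

\subsection{History of the problem}

For a prescribed scalar potential, pointwise decay goes back to \cite{JoSoSo}; see \cite{BecGol} for a scaling-critical class. For prescribed static magnetic potentials, Strichartz estimates were proved in \cite{ErGoSc} and the $L^1\to L^\infty$ estimate in \cite{BecKwo}. Later work with prescribed fields includes \cite{DaGaZh}, on wave operators for scaling-critical potentials in the plane.

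For the coupled system (\ref{ms}), local solutions were constructed in \cite{NakTsu} and global weak solutions in \cite{GuNaSt}. Global well-posedness is due to Nakamura and Wada \cite{NakWad} and, in the energy space, to Bejenaru and Tataru \cite{BejTat}. These results give no decay.

The scattering theory has been developed from $t=\infty$: one prescribes the asymptotic state and constructs a solution that approaches it. Tsutsumi \cite{Tsu} did this for small states whose velocities avoid the speed of light. Shimomura \cite{Shi} removed the condition on the velocities, and Ginibre and Velo \cite{GinVel1}, \cite{GinVel2}, \cite{GinVel3} removed the size restrictions. These papers are the closest to ours. They do not say what happens to the solution with given initial data. To our knowledge, neither its decay rate nor its asymptotics was known, even for small data.

The corresponding initial value problem has been solved for the Hartree equation \cite{HayNau}, \cite{KatPus}, where there is no radiation. There are also global results for the massive Maxwell--Klein--Gordon and Maxwell--Dirac systems \cite{FaWaYa}, \cite{HeIfSp}, where matter moves more slowly than light.

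Several of our tools are taken from \cite{GinVel1}, \cite{GinVel3}. They are the use of self-similar variables for (\ref{ms}), the wave equation for $x\cdot A$, the scaling vector field, and a phase correction built from a time-dependent frequency truncation of the potential. The local conservation of charge is exploited in \cite{GinVel4} for Hartree equations, and trading two space derivatives for one time derivative goes back to Kato \cite{Kat}. In \cite{GinVel1}, \cite{GinVel3} the wave equation is integrated from $t=\infty$, so the self-similar field inherits the regularity of its source. For the initial value problem it must be integrated forward. The three steps above are designed for the singularity that then appears.

\section{Preliminaries}
\subsection{Definitions and notations}\lb{notations}

We write $\la x\ra=\sqrt{1+|x|^2}$, $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, and $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\dd x$. Without loss of generality, $\sigma\leq1/30$.

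Let $\delta>0$ be small and let $N\geq1/\delta$ be even. An exponent $c+$ stands for $c+C\delta$, where $C$ is an absolute constant, independent of $\delta$ and $N$. Only finitely many such exponents occur. We fix $\delta$ so small that all the strict numerical inequalities below survive these corrections, and then we fix $N$.

Let $\chi$ be smooth, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For every real $k>0$ let
$$
P_{\leq k}=\chi(|\nabla|/k),\qquad P_{>k}=I-P_{\leq k},\qquad P_k=P_{\leq k}-P_{\leq k/2}.
$$
Sums over frequencies are dyadic. If $F\in\la x\ra L^2$, then $P_{\leq k}F\to0$ in $\mc S'$ as $k\to0$, so $F=\sum_kP_kF$. This applies each time we sum over low frequencies.

Besides Bernstein's inequality, we use four standard estimates. The first is the Gagliardo--Nirenberg--Moser inequality: if $|\alpha_1|+\dots+|\alpha_q|=r\geq1$, then
\be\lb{moser}
\|\partial^{\alpha_1}f_1\cdots\partial^{\alpha_q}f_q\|_2\les\sum_{i}\|\nabla^rf_i\|_2\prod_{l\neq i}\|f_l\|_\infty.
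\ee
The second is weighted interpolation, see \cite{NahPon}: for $b,r\geq0$ and $0\leq\eta\leq1$,
\be\lb{interp}
\|\la x\ra^{\eta b}f\|_{H^{(1-\eta)r}}\les\|\la x\ra^bf\|_2^\eta\,\|f\|_{H^r}^{1-\eta}.
\ee
The last two concern the free propagators. For $2\leq p\leq\infty$ and $\tau\in\R$,
\be\lb{wave}
\|e^{i\tau|\nabla|}P_kf\|_p\les k^{3-6/p}\la k\tau\ra^{2/p-1}\|P_kf\|_{p'},
\ee
\be\lb{schr}
\|e^{i\tau\Delta}P_kf\|_\infty\les\la k^2\tau\ra^{3/2}\|f\|_\infty.
\ee

\subsection{Self-similar coordinates}

For $t\geq1$ let $v=x/t$ and define $w$ and $a$ by
$$
u(t,x)=(it)^{-3/2}e^{i|x|^2/2t}w(t,v),\qquad A(t,x)=t^{-1}a(t,v).
$$
Time derivatives of functions of $(t,v)$ are taken at fixed $v$. Then $\Div a=0$, the norm $\|w\|_2=\|u\|_2$ is conserved, and $\|w\|_\infty=t^{3/2}\|u\|_\infty$. The Schr\"{o}dinger equation becomes
\be\lb{weq}
i\partial_tw=\frac1{2t^2}D^2w+\frac1tVw,
\ee
where
$$
D=-i\nabla_v-a,\qquad V=\Phi-v\cdot a,\qquad\Phi=(-\Delta)^{-1}\rho,\qquad\rho=|w|^2.
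$$
Also, $\phi=t^{-1}\Phi(t,v)$ and $j=t^{-3}g(t,v)$, where
\be\lb{gdef}
g=v\rho+t^{-1}m,\qquad m=\im(\ov w\nabla w)-a\rho.
\ee
Equation (\ref{weq}) implies the continuity equation
\be\lb{cont}
\partial_t\rho=-t^{-2}\Div m.
\ee
We measure the current at frequency $\nu$ by
$$
[g]_\nu=\sum_{|\beta|\leq2}\|P_\nu(v^\beta g)\|_{L^1\cap L^2}.
$$

\subsection{The free and the radiated field}

We treat Theorems \ref{thm1} and \ref{thm2} together. Thus the data have the form (\ref{data}) with $t_*\geq1$, and $\epsilon=\|w_*\|_\Sigma$. For $t_*=1$ this number is comparable to $\|u_0\|_\Sigma$, by (\ref{mixed}) below.

Let $U(\tau)=\sin(\tau|\nabla|)/|\nabla|$ and
$$
\mc Rg(t)=\int_0^tU(t-s)\,\PP\big[s^{-3}g(s,\cdot/s)\big]\dd s.
$$
If $g$ is bounded in $L^1\cap L^2$, the integrand is $O(s^{-1/2})$ in $L^2$, by Sobolev's inequality. Extend the current by $g(s)=0$ for $s<t_*$. Then $A=\Af+\Ar$ for $t\geq t_*$, where $\Af$ is the free wave with the data (\ref{data}) and $\Ar=\mc Rg$.

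Let $S=t\partial_t+x\cdot\nabla_x$. To a divergence-free field $A$ we associate four functions $F$, each with two indices $\ell$ and $n$:
\be\lb{table}
\begin{array}{c|cccc}
F&A&(1+S)A&x\cdot A&S(x\cdot A)\\ \hline
(\ell,n)&(1,0)&(1,1)&(0,1)&(0,2)\\
t^\ell F(t,tv)&a&t\partial_ta&v\cdot a&t\partial_t(v\cdot a)
\end{array}
\ee
The first and last rows are related by
\be\lb{scale}
\|P_\lambda[t^\ell F(t,t\,\cdot)]\|_p=t^{\ell-3/p}\|P_kF(t)\|_p,\qquad\lambda=kt.
\ee

\subsection{Auxiliary results}

\begin{lemma}\lb{weights}
For smooth data, $u\in C^1(\R;\mc S)$. For $t\geq1$,
\be\lb{mixed}
\|w\|_{H^N}\les t^N\big(\|u\|_{H^N}+\|\la x/t\ra^Nu\|_2\big),\qquad\|u\|_{H^N}\les\|w\|_\Sigma.
\ee
If $\|A\|_\infty\les1$ on $[t_*,t]$, then
\be\lb{weight}
\|\la x/t\ra^Nu(t)\|_2\les\epsilon+\sup_{t_*\leq s\leq t}\|u(s)\|_{H^N}.
\ee
\end{lemma}
\begin{proof}
We have $\partial_t|u|^2+\Div j=0$ and $|j|\leq|u|\,|(-i\nabla-A)u|$. Hence for $b,R\geq1$
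$$
\Big|\frac d{dt}\|\min(\la x\ra,R)^bu\|_2\Big|\leq b\,\|\la x\ra^{b-1}(-i\nabla-A)u\|_2.
$$
The right-hand side is locally bounded in time when $b=1$. Since $u\in C(\R;H^n)$ for all $n$, by (\ref{interp}) it is also locally bounded whenever $\|\la x\ra^{b-1/2}u\|_2$ is. Letting $R\to\infty$ and raising $b$ in steps of $1/2$ shows that $u$ is locally bounded in $\mc S$. Continuity follows by interpolation, and differentiability from the equation.

For $b=N$, the same inequality and (\ref{interp}) give $\frac d{dt}\|\la x\ra^Nu\|_2^{1/N}\les\|u\|_{H^N}^{1/N}$. Since $\|\la x\ra^Nu(t_*)\|_2\leq t_*^N\epsilon$, this proves (\ref{weight}).

The operator $\nabla_v$ acting on $w$ corresponds to $t\nabla_x-ix$ acting on $u$. A product of at most $N$ such operators is a combination of terms $t^cx^\beta\partial^\alpha$ with $|\alpha|\leq c\leq N-|\beta|$. By (\ref{interp}),
$$
\|x^\beta\partial^\alpha u\|_2\les\|\la x\ra^Nu\|_2^{|\beta|/N}\|u\|_{H^N}^{1-|\beta|/N}\les t^{|\beta|}\big(\|u\|_{H^N}+\|\la x/t\ra^Nu\|_2\big).
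$$
This is the first part of (\ref{mixed}). The second follows in the same way, because $\nabla_x$ corresponds to $iv+t^{-1}\nabla_v$.
\end{proof}

\begin{lemma}\lb{free}
Let $F$ be one of the four functions (\ref{table}) associated to $\Af$. For $2\leq p\leq\infty$ and $t\geq t_*$,
$$
\|P_kF(t)\|_p+k^{-1}\|P_k\partial_tF(t)\|_p\les M\,k^{\ell-3/p}\la kt\ra^{2/p-1}\min\big((kt_*)^\sigma,(kt_*)^{-2}\big).
$$
In particular, $\|\Af(t)\|_\infty\les Mt^{-1}$.
\end{lemma}
\begin{proof}
By scaling we may take $t_*=1$ and $M=1$. Say that $f$ has order $-d$ if $|\partial^\alpha f|\les\la x\ra^{-d-|\alpha|}$ for $|\alpha|\leq6$. If $0<d<3$, then
\be\lb{symlp}
\|P_kf\|_1\les\min(k^{d-3},k^{-6}).
\ee
Indeed, for $k\geq1$ we use $\|P_kf\|_1\les k^{-6}\|\nabla^6f\|_1$. For $k\leq1$ we apply this inequality to $(1-\chi(k|x|))f$ and estimate $\chi(k|x|)f$ directly in $L^1$.

Each of the four functions is a free wave, because $S$ preserves free waves and $\Delta(x\cdot A)=x\cdot\Delta A$ when $\Div A=0$. If a free wave has data $(f_0,f_1)$ at $t=1$, then applying $S$ produces the data $(f_1+x\cdot\nabla f_0,\ f_1+x\cdot\nabla f_1+\Delta f_0)$. So in all four cases $F(1)$ has order $-\ell-\sigma$ and $\partial_tF(1)$ has order $-\ell-1-\sigma$. By (\ref{symlp}) and Bernstein's inequality,
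$$
\|P_kF(1)\|_{p'}+k^{-1}\|P_k\partial_tF(1)\|_{p'}\les k^{\ell-3+3/p}\min(k^\sigma,k^{-3}).
$$
Now apply (\ref{wave}) and $\la kt\ra\les\la k\ra\la k(t-1)\ra$.
\end{proof}

The next lemma estimates the radiated field. It involves no time derivative of the current.

\begin{lemma}\lb{duhamel}
Let $\la v\ra^2g(s)$ be bounded in $L^1\cap L^2$, locally uniformly in $s\geq0$. Let $F$ be one of the four functions (\ref{table}) associated to $\mc Rg$. For $2\leq p\leq\infty$,
\be\lb{duh}
\|P_kF(t)\|_p\les k^{\ell-3/p}\int_0^{kt}\la kt-\nu\ra^{2/p-1}\la\nu\ra^{n-3/p}\,[g(\nu/k)]_\nu\dd\nu.
\ee
When $F=\mc Rg$, the same bound holds for $k^{-1}\|P_k\partial_tF(t)\|_p$.
\end{lemma}
\begin{proof}
We use two identities:
$$
x\cdot U(\tau)G=U(\tau)(x\cdot G)\ \text{ if }\Div G=0,\qquad S[U(t-s)G]=U(t-s)(1+x\cdot\nabla)G+sU'(t-s)G.
$$
In each of them the two sides are free waves with the same data. As $U(0)=0$, it follows that
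$$
F(t)=\int_0^t\Big(s^{-2-\ell}\,U(t-s)[h_1(s,\cdot/s)]+s^{-1-\ell}\,U'(t-s)[h_2(s,\cdot/s)]\Big)\dd s.
$$
Since $\PP$ commutes with $v\cdot\nabla$, in the four cases the pair $(h_1,h_2)$ is
$$
(\PP g,\ 0),\qquad(\PP\tilde g,\ \PP g),\qquad(v\cdot\PP g,\ 0),\qquad(v\cdot\PP\tilde g,\ v\cdot\PP g),\qquad\text{where }\tilde g=(2+v\cdot\nabla)g.
$$
Away from $\xi=0$, the operators $\PP$ and $[v_i,\PP]$ are smooth Fourier multipliers, homogeneous of degrees $0$ and $-1$. Moreover, $\tilde g=\sum_l\partial_l(v_lg)-g$ and $v_i\tilde g=\sum_l\partial_l(v_iv_lg)-2v_ig$. Therefore
$$
\|P_\nu h_1\|_{p'}+\nu\|P_\nu h_2\|_{p'}\les\nu^{\ell-1}\la\nu\ra^n\sum_{|\beta|\leq2}\|P_\nu(v^\beta g)\|_{p'}\les\nu^{\ell-1+3/p}\la\nu\ra^{n-3/p}[g]_\nu,
$$
by Bernstein's inequality for $\nu\leq1$ and interpolation for $\nu\geq1$. By (\ref{wave}) and scaling,
$$
\|P_kF(t)\|_p\les\int_0^tk^{2-6/p}\la k(t-s)\ra^{2/p-1}s^{1-\ell-3/p}\big(\|P_{ks}h_1(s)\|_{p'}+ks\|P_{ks}h_2(s)\|_{p'}\big)\dd s.
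$$
The substitution $\nu=ks$ gives (\ref{duh}). Differentiating $\mc Rg$ in time replaces $U$ by $U'$, which costs a factor of $k$.
\end{proof}

\section{Proof of main results}

Let $\theta=0.26$ and
$$
\mc N(t)=t^{-\delta}\big(\|u(t)\|_{H^N}+\|\la x/t\ra^Nu(t)\|_2+\|w(t)\|_\infty\big)+t^{-\theta}\|w(t)\|_{H^2}.
$$
For $T\geq t_*$ let
$$
X=X(T)=\epsilon+\sup_{t_*\leq t\leq T}\mc N(t),\qquad Y=Y(T)=\sup_{t_*\leq t\leq T}t^{1-\delta}\|\Ar(t)\|_\infty.
$$
Both are continuous in $T$. We have $Y(t_*)=0$ and, by (\ref{mixed}), $X(t_*)\leq C_0\epsilon$ for an absolute constant $C_0\geq1$. We always have $\epsilon\leq M$, and we set $K=4C_0M$.

\begin{assumption}\lb{a1}
$X(T)\leq K$ and $Y(T)\leq1$.
\end{assumption}

In Sections \ref{bilinear} and \ref{linear} this assumption is in force and $t\in[t_*,T]$. Implicit constants may depend on $\sigma$ and $M$, but not on $\epsilon$, $t_*$, or $T$.

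\subsection{Bilinear estimates}\lb{bilinear}

By Lemma \ref{free} and Assumption \ref{a1},
\be\lb{crude}
\|a(t)\|_\infty=t\|A(t)\|_\infty\les t^\delta,\qquad\|u(t)\|_\infty\leq Xt^{-3/2+\delta},\qquad\|u(t)\|_2\leq X.
\ee

\begin{lemma}\lb{energy}
$\|\nabla_{t,x}A\|_{H^{N-1}}+\|\nabla\phi\|_{H^{N-1}}\les1$ and $\|j\|_{H^{N-1}}\les X^2t^{-3/2+}$.
\end{lemma}
\begin{proof}
By (\ref{moser}) and (\ref{crude}),
$$
\|j\|_{H^{N-1}}\les\|u\|_\infty\|u\|_{H^N}+\|u\|_\infty^2\|\nabla A\|_{H^{N-2}}\les X^2t^{-3/2+}\big(1+\|\nabla A\|_{H^{N-2}}\big).
$$
By (\ref{sym}), $\|\nabla_{t,x}A(t_*)\|_{H^{N-1}}\les1$. The energy inequality for the wave equation and Gronwall's lemma give the bounds for $A$ and $j$. Finally, $\|\nabla\phi\|_{H^{N-1}}\les\||u|^2\|_{6/5}+\||u|^2\|_{H^{N-2}}\les1$.
\end{proof}

\begin{proposition}\lb{current}
One has
\be\lb{mbound}
\|\la v\ra^6\partial_t\rho\|_2\les X^2t^{-2+\theta+},\qquad\|\la v\ra^6m\|_2\les X^2t^{1/2+},
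\ee
and, for every $\nu>0$,
\be\lb{gbound}
\|P_\nu\rho(t)\|_{L^1\cap L^2}+[g(t)]_\nu\les X^2\la\nu\ra^{-1.47}\la\nu/t\ra^{-3/2}.
\ee
\end{proposition}
The point is that (\ref{gbound}) does not grow with $t$, although the bounds in Assumption \ref{a1} do.
\begin{proof}
Let $z=\la v\ra^3w$. We first show that
\be\lb{zbound}
\|z\|_\infty\les Xt^{0+},\qquad\|z\|_{H^r}\les Xt^{\theta+r-2+}\quad(r=2,3,4).
\ee
By (\ref{mixed}), $\|w\|_{H^N}\les Xt^{N+\delta}$. Interpolating with $\|w\|_{H^2}\leq Xt^\theta$ and using $1/N\leq\delta$ gives $\|w\|_{H^r}\les Xt^{\theta+r-2+}$ for real $r\in[2,5]$. Also, $\|\la v\ra^Nw\|_2\leq Xt^\delta$. The second part of (\ref{zbound}) now follows from (\ref{interp}) with $\eta=3/N$. With $\eta=1/2$ we get $\|\la v\ra^{N/2}w\|_\infty\les\|\la v\ra^{N/2}w\|_{H^2}\les Xt^2$. The first part follows, because $|z|=|w|^{1-6/N}|\la v\ra^{N/2}w|^{6/N}$.

Write $|F|_r=\|\la v\ra^6F\|_{H^r}$. Note that
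$$
\la v\ra^6\rho=|z|^2,\qquad\la v\ra^6m=\im(\ov z\nabla z)-a|z|^2.
$$
By Lemma \ref{energy} and scaling, $\|\nabla^ra\|_2\les t^{r-1/2}$ for $1\leq r\leq3$. Hence (\ref{moser}), (\ref{crude}), and (\ref{zbound}) yield
\be\lb{rm}
|\rho|_2\les X^2t^{\theta+},\qquad|\rho|_3\les X^2t^{1+\theta+},\qquad|m|_1\les X^2t^{1/2+},\qquad|m|_3\les X^2t^{5/2+}.
\ee
Since $\Div a=0$, no derivative falls on $a$ in $\Div m$, and
$$
|\Div m|_0\les\|\ov z\nabla z\|_{H^1}+\|a\|_\infty|\rho|_1\les X^2t^{\theta+}.
$$
Together with (\ref{cont}), this proves (\ref{mbound}).

For $|\beta|\leq3$, the function $v^\beta\la v\ra^{-6}$ and its derivatives are in $L^2\cap L^\infty$. Therefore
\be\lb{lp}
\|P_\nu(v^\beta F)\|_{L^1\cap L^2}\les\la\nu\ra^{-r}|F|_r,\qquad r=0,1,2,3.
\ee
By (\ref{gdef}), it suffices to bound the left-hand side of (\ref{lp}) by the right-hand side of (\ref{gbound}) for $F=\rho$ and $F=t^{-1}m$.

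If $\nu\geq t$, take $r=3$. In both cases we get $X^2\nu^{-3}t^{3/2+}\les X^2\nu^{-1.47}(t/\nu)^{3/2}$.

If $\nu\leq t$ and $F=t^{-1}m$, take $r=1$. We get $X^2\la\nu\ra^{-1}t^{-1/2+}\les X^2\la\nu\ra^{-1.47}$.

If $\nu\leq t$ and $F=\rho$, let $t_0=\max(t_*,\min(t,\la\nu\ra^2))$. Then $|\rho(t_0)|_2\les X^2\la\nu\ra^{2\theta+}$. This follows from $\|w_*\|_\Sigma\leq X$ if $t_0=t_*$, and from (\ref{rm}) otherwise. If $t_0<t$, then $t_0\geq\la\nu\ra^2$, so by (\ref{mbound})
$$
|\rho(t)-\rho(t_0)|_0\les X^2t_0^{-1+\theta+}\les X^2\la\nu\ra^{-2+2\theta+}.
$$
Apply (\ref{lp}) with $r=2$ to $\rho(t_0)$ and with $r=0$ to the difference. Since $2-2\theta=1.48>1.47$, this completes the proof.
\end{proof}

\subsection{Linear estimates}\lb{linear}

We begin with the wave equation.

\begin{proposition}\lb{field}
One has
\be\lb{f1}
\|\Ar\|_\infty\les X^2t^{-1}\log2t,\qquad\|\nabla_{t,x}A\|_\infty+\|\nabla\phi\|_\infty\les t^{-1},
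\ee
\be\lb{f2}
\|t\partial_ta\|_4+\|\nabla V\|_4\les1,
\ee
and, for every $\mu\geq1$,
\be\lb{f3}
\|\Delta P_{\leq\mu}V\|_2\les\mu^{1/2},\qquad\|P_{>\mu/2}V\|_2\les\mu^{-3/2},\qquad\|P_{>\mu}V\|_\infty\les\mu^{-1/2},\qquad\|P_{>\mu}t\partial_tV\|_2\les\mu^{-1.47}.
\ee
\end{proposition}
\begin{proof}
By (\ref{gbound}), $[g(\nu/k)]_\nu\les X^2\la\nu\ra^{-1.47}\la k\ra^{-3/2}$. We insert this in Lemma \ref{duhamel} and use
\be\lb{conv}
\int_0^\lambda\la\lambda-\nu\ra^{-c}\la\nu\ra^{-d}\dd\nu\les\la\lambda\ra^{-c},\qquad0\leq c\leq1<d.
\ee
Here $d=1.47+3/p-n$, which exceeds $1$ when $(n,p)$ is $(0,\infty)$, $(1,4)$, or $(1,2)$. In these cases the functions associated to $\Ar$ satisfy
\be\lb{type}
\|P_kF\|_p\les X^2k^{\ell-3/p}\la kt\ra^{2/p-1}\la k\ra^{-3/2}.
\ee
When $(n,p)=(2,2)$ we have $c=0$ and $d=0.97$, so (\ref{type}) holds with an extra factor $\la kt\ra^{0.03}$. By Lemma \ref{free}, the functions associated to $\Af$ obey the same bounds without the factor $X^2$.

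The case $(0,\infty)$ gives
$$
\|P_k\Ar\|_\infty+k^{-1}\|P_k\nabla_{t,x}\Ar\|_\infty\les X^2k\la kt\ra^{-1}\la k\ra^{-3/2},
$$
and likewise for $\Af$. Summing in $k$ proves the bounds for the magnetic potential in (\ref{f1}).

By (\ref{scale}), the other cases give, for all $\lambda>0$,
\be\lb{dyadic}
\|P_\lambda t\partial_ta\|_4+\lambda\|P_\lambda(v\cdot a)\|_4\les\lambda^{1/4}\la\lambda\ra^{-1/2},\qquad\|P_\lambda(v\cdot a)\|_2\les\lambda^{-3/2},
\ee
and $\|P_\lambda t\partial_t(v\cdot a)\|_2\les\lambda^{-1.47}$ for $\lambda\geq1$.

For the Coulomb potential, Proposition \ref{current} gives
$$
\|P_\lambda\Phi\|_2\les\lambda^{-2}\min(\lambda^{3/2},\lambda^{-1.47}),\qquad\|P_\lambda t\partial_t\Phi\|_2\les\lambda^{-2}.
$$
By Bernstein's inequality, $\Phi$ satisfies all the bounds just stated for $v\cdot a$, and hence so does $V$. Also, $\|\nabla\phi\|_\infty=t^{-2}\|\nabla\Phi\|_\infty\les t^{-2}$.

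Summing in $\lambda$ now yields (\ref{f2}) and (\ref{f3}). For the third bound in (\ref{f3}) we use $\|P_\lambda V\|_\infty\les\lambda^{3/4}\|P_\lambda V\|_4\les\la\lambda\ra^{-1/2}$.
\end{proof}

We turn to Schr\"{o}dinger's equation. For high derivatives we commute with powers of the magnetic Laplacian, so that the large field multiplies only terms of lower order.

\begin{proposition}\lb{high}
One has $\|u\|_{H^N}+\|\la x/t\ra^Nu\|_2\les Xt^{\delta-\delta/N}$. Moreover, $\mc N(t)\les\epsilon e^{Ct}$, with $C=C(\sigma,M)$.
\end{proposition}
\begin{proof}
Let $D_A=-i\nabla_x-A$, $\mc H=D_A^2$, and $N=2J$. The difference $\mc H^Ju-(-\Delta)^Ju$ is a sum of products of derivatives of $A$ and $u$, linear in $u$, with at most $N-1$ derivatives in total. By (\ref{moser}), (\ref{crude}), and Lemma \ref{energy}, its $L^2$ norm is $\les\|u\|_{H^{N-1}}+\|u\|_\infty\les\|u\|_{H^{N-1}}$. By interpolation,
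\be\lb{equiv}
\|u\|_{H^N}\sim\|\mc H^Ju\|_2+\|u\|_2.
\ee
Since $[i\partial_t-\phi,D_A]=iE$,
$$
\big(i\partial_t-\phi-\tfrac12\mc H\big)\mc H^Ju=i\sum_{l=0}^{J-1}\mc H^{J-1-l}(E\cdot D_A+D_A\cdot E)\mc H^lu.
$$
The right-hand side is a sum of products of derivatives of $A$, $E$, and $u$, linear in $E$ and in $u$, again with at most $N-1$ derivatives in total. We apply (\ref{moser}), placing $u$ in $L^2$ when there are no derivatives. By (\ref{f1}) and Lemma \ref{energy},
\be\lb{hn}
\frac d{dt}\|\mc H^Ju\|_2\les\|E\|_\infty\|u\|_{H^{N-1}}+\|u\|_\infty\les t^{-1}\|u\|_{H^{N-1}}+\|u\|_\infty.
\ee
Now $\|u\|_{H^{N-1}}\leq\|u\|_2^{1/N}\|u\|_{H^N}^{1-1/N}\leq Xt^{\delta-\delta/N}$ and $\|u\|_\infty\leq Xt^{-3/2+\delta}$. Integrating (\ref{hn}) and using (\ref{equiv}) and (\ref{weight}) proves the first claim.

The right-hand side of (\ref{hn}) is also $\les\|u\|_{H^N}$. By Gronwall's lemma, $\|u\|_{H^N}\les\epsilon e^{Ct}$. The other terms of $\mc N$ are then controlled by Lemma \ref{weights} and Sobolev's inequality, after increasing $C$.
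\end{proof}

For the next two proofs we record a consequence of Assumption \ref{a1}, (\ref{crude}), and the inequalities $\|\nabla w\|_2^2\les\|w\|_2\|w\|_{H^2}$ and $\|\nabla w\|_4^2\les\|w\|_\infty\|w\|_{H^2}$:
\be\lb{grad}
\|\nabla w\|_2+\|\nabla w\|_4+\|Dw\|_4\les Xt^{0.13+}.
\ee

\begin{proposition}\lb{h2}
$\|w(t)\|_{H^2}\les Xt^{0.255+}$.
\end{proposition}
\begin{proof}
Let $\mu=t^{0.51}$, $V_<=P_{\leq\mu}V$, $V_>=P_{>\mu}V$, and
$$
L(t)=\tfrac12D^2+tV_>.
$$
Since $D^2=-\Delta+2ia\cdot\nabla+|a|^2$, estimates (\ref{crude}), (\ref{f3}), and (\ref{grad}) give
\be\lb{ldelta}
\|Lw+\tfrac12\Delta w\|_2\les\|a\|_\infty\|\nabla w\|_2+\|a\|_\infty^2\|w\|_2+t\mu^{-3/2}\|w\|_\infty\les Xt^{0.235+}.
\ee
Equation (\ref{weq}) reads $i\partial_tw=(t^{-2}L+t^{-1}V_<)w$. Therefore
$$
\big(i\partial_t-t^{-2}L-t^{-1}V_<\big)Lw=i(\partial_tL)w+t^{-1}[L,V_<]w.
$$
Using $\Div a=0$, we compute
$$
\partial_tL=-\partial_ta\cdot D+\partial_t(tV_>),\qquad[L,V_<]=-i\nabla V_<\cdot D-\tfrac12\Delta V_<.
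$$
No space derivative of $a$ or of $V_>$ appears. The operator $t^{-2}L+t^{-1}V_<$ is symmetric on $\mc S$, so
$$
t\frac d{dt}\|Lw\|_2\leq\big(\|t\partial_ta\|_4+\|\nabla V_<\|_4\big)\|Dw\|_4+\big(\|\Delta V_<\|_2+t\|\partial_t(tV_>)\|_2\big)\|w\|_\infty.
$$
The first product is $\les Xt^{0.13+}$, by (\ref{f2}) and (\ref{grad}). By (\ref{f3}), $\|\Delta V_<\|_2\les\mu^{1/2}=t^{0.255}$. Finally,
$$
\partial_t(tV_>)=V_>+P_{>\mu}t\partial_tV+t(\partial_tP_{>\mu})V,
$$
where $t\,\partial_tP_{>\mu}$ is a bounded multiplier supported in $\mu\leq|\xi|\leq2\mu$. By (\ref{f3}) again,
$$
t\|\partial_t(tV_>)\|_2\les t\mu^{-1.47}=t^{0.2503}.
$$
Thus $\frac d{dt}\|Lw\|_2\les Xt^{-1+0.255+}$. We integrate from $t_*$, where $\|\Delta w_*\|_2\les X$, and use (\ref{ldelta}) at both endpoints.
\end{proof}

To bound $w$ pointwise, we remove the low frequencies of $V$ with a phase. Let
\be\lb{phase}
\Theta(t)=\int_{t_*}^tP_{\leq s^{1/4}}V(s)\frac{ds}s,\qquad f=e^{i\Theta}w.
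\ee

\begin{proposition}\lb{linf}
One has $\|\partial_tf\|_2\les Xt^{-9/8}$ and $\|P_\lambda f(t)\|_\infty\les X\lambda^{-1/100}$ for $\lambda\geq1$. Consequently, $\|w(t)\|_\infty\les X$.
\end{proposition}
\begin{proof}
By (\ref{f2}) and (\ref{f3}), $\|\nabla\Theta\|_4\les\log2t$ and $\|\Delta\Theta\|_2\les t^{1/8}$. Since
$$
\Delta f=e^{i\Theta}\big(\Delta w+2i\nabla\Theta\cdot\nabla w+(i\Delta\Theta-|\nabla\Theta|^2)w\big),
$$
it follows from (\ref{grad}) that $\|f\|_{H^2}\les Xt^\theta$. By (\ref{weq}),
\be\lb{feq}
i\partial_tf+\frac1{2t^2}\Delta f=R_1+R_2,
\ee
where
$$
R_1=\frac{e^{i\Theta}}{2t^2}\Big(2i(a+\nabla\Theta)\cdot\nabla w+\big(|a|^2-|\nabla\Theta|^2+i\Delta\Theta\big)w\Big),\qquad R_2=\frac1t\big(P_{>t^{1/4}}V\big)f.
$$
By (\ref{crude}), (\ref{f3}), and (\ref{grad}),
$$
\|R_1\|_2\les Xt^{-1.87+},\qquad\|R_2\|_2\les Xt^{-9/8},\qquad\|R_2\|_\infty\les Xt^{-9/8+}.
$$
The bound for $\partial_tf$ follows.

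Fix $\lambda\geq1$ and let $t_0=\max(t_*,\min(t,\lambda^{15/8}))$. Duhamel's formula for (\ref{feq}) is
$$
f(t)=e^{\frac i2(\frac1{t_0}-\frac1t)\Delta}f(t_0)-i\int_{t_0}^te^{\frac i2(\frac1s-\frac1t)\Delta}\big(R_1(s)+R_2(s)\big)\dd s.
$$
We apply $P_\lambda$ and estimate the three terms in $L^\infty$.

By Bernstein's inequality, the first term is $\les\lambda^{-1/2}\|f(t_0)\|_{H^2}$. If $t_0=t_*$, then $f(t_0)=w_*$ and this is $\les X\lambda^{-1/2}$. Otherwise $t_0\leq\lambda^{15/8}$, and the bound is
$$
X\lambda^{-\frac12+\frac{15}8\theta}=X\lambda^{-1/80}.
$$
The integral is present only if $t_0<t$, in which case $t_0\geq\lambda^{15/8}$. By Bernstein's inequality, $R_1$ contributes
$$
\les\lambda^{3/2}\int_{t_0}^t\|R_1\|_2\dd s\les X\lambda^{\frac32-\frac{15}8\cdot0.87+}\les X\lambda^{-1/8}.
$$
For $R_2$ we use (\ref{schr}), with $\lambda^2(\frac1s-\frac1t)\leq\lambda^2/t_0\leq\lambda^{1/8}$. Its contribution is
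$$
\les\lambda^{3/16}\int_{t_0}^t\|R_2\|_\infty\dd s\les X\lambda^{\frac3{16}-\frac{15}{64}+}=X\lambda^{-\frac3{64}+}.
$$
This proves the bound for $P_\lambda f$. Since $\|P_{\leq1}f\|_\infty\les\|f\|_2\leq X$ and $|f|=|w|$, the last claim follows by summation.
\end{proof}

\subsection{The continuity argument and the proof of the main results}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Let $\kappa=\delta/N$. By Propositions \ref{field}--\ref{linf}, there is $C_1=C_1(\sigma,M)$ such that Assumption \ref{a1} implies, for $t_*\leq t\leq T$,
$$
\mc N(t)\leq C_1\min\big(Xt^{-\kappa},\ \epsilon e^{C_1t}\big),\qquad t^{1-\delta}\|\Ar(t)\|_\infty\leq C_1X^2t^{-\kappa}.
$$
Choose $T_0$ such that $C_1K^2T_0^{-\kappa}\leq1/2$.

If $t_*\geq T_0$, then $X\leq\epsilon+X/2$. Hence $X\leq2\epsilon\leq K/2$, and also $Y\leq1/2$.

If $t_*=1$, we use the first bound in the minimum for $t\geq T_0$ and the second for $t\leq T_0$. This gives
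$$
X\leq\epsilon+C_1e^{C_1T_0}\epsilon+X/2.
$$
Hence $X\leq C_2\epsilon$ and $Y\leq C_1C_2^2\epsilon^2$, with $C_2=C_2(\sigma,M)$. If $\epsilon_0$ is small, then again $X\leq K/2$ and $Y\leq1/2$.

In both cases Assumption \ref{a1} holds at $T=t_*$ and improves itself strictly. By continuity it holds for every $T$, with $X\les\epsilon$. Now (\ref{decay}) follows from Proposition \ref{linf}, (\ref{f1}), and Lemma \ref{free}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
All the preceding estimates now hold for $t\geq t_*$, with $X\les\epsilon$. From here on, constants may depend on $t_*$.

By Proposition \ref{linf}, $f(t)$ converges in $L^2$ to some $f_+$, at the rate $\epsilon t^{-1/8}$, and $\|P_\lambda f_+\|_\infty\les\epsilon\lambda^{-1/100}$. Splitting at the frequency $\Lambda=t^{1/20}$, we get
\be\lb{fconv}
\|f(t)-f_+\|_{L^2\cap L^\infty}\les\epsilon\big(\Lambda^{3/2}t^{-1/8}+\Lambda^{-1/100}\big)\les\epsilon t^{-1/2000}.
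\ee
Let $\rho_+=|f_+|^2$ and $g_+=v\rho_+$. By (\ref{mbound}) and (\ref{gbound}),
\be\lb{gconv}
\|\la v\ra^6(\rho(t)-\rho_+)\|_2+\|\la v\ra^2(g(t)-g_+)\|_{L^1\cap L^2}\les\epsilon^2t^{-1/3},\qquad[g_+]_\nu\les\epsilon^2\la\nu\ra^{-1.47}.
\ee
Recall that $g(s)=0$ for $s<t_*$ and that $\sigma\leq1/30$. For every $s>0$ we obtain
$$
[g(s)-g_+]_\nu\les\min\big(\la\nu\ra^{-1.47},s^{-1/3}\big)\leq\la\nu\ra^{-1.3}s^{-\sigma}.
$$
Define $a_+$ and $V_+$ by (\ref{aplus}). By scaling, $\mc Rg_+(t,x)=t^{-1}a_+(x/t)$, and
$$
A-\mc Rg_+=\Af+\mc R(g-g_+).
$$
We estimate the first and third functions in (\ref{table}) for this field, with $p=4$. For $\mc R(g-g_+)$, the integral in (\ref{duh}) is
$$
\les k^\sigma\int_0^{kt}\la kt-\nu\ra^{-1/2}\nu^{-\sigma}\la\nu\ra^{-1.05}\dd\nu\les k^\sigma\la kt\ra^{-1/2}.
$$
Lemma \ref{free} gives the same factor for $\Af$. By (\ref{scale}),
$$
\|P_\lambda(a-a_+)\|_4+\lambda\|P_\lambda(v\cdot a-v\cdot a_+)\|_4\les(\lambda/t)^\sigma\lambda^{1/4}\la\lambda\ra^{-1/2}.
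$$
We sum in $\lambda$, using Bernstein's inequality for the second term. Since also $\|(-\Delta)^{-1}(\rho-\rho_+)\|_\infty\les\|\rho-\rho_+\|_{L^1\cap L^2}$, we conclude that
\be\lb{vconv}
\|a(t)-a_+\|_4+\|V(t)-V_+\|_\infty\les t^{-\sigma}.
\ee
By (\ref{sym}), $V(t_*)$ is bounded, and therefore so is $V_+$.

By (\ref{phase}), (\ref{f3}), and (\ref{vconv}),
$$
\|\partial_t(\Theta-V_+\log t)\|_\infty\leq t^{-1}\big(\|V-V_+\|_\infty+\|P_{>t^{1/4}}V\|_\infty\big)\les t^{-1-\sigma}.
$$
Thus $\Theta=V_+\log t+\Theta_++O(t^{-\sigma})$ in $L^\infty$, for a real function $\Theta_+$. Let $w_+=e^{-i\Theta_+}f_+$, so that $|w_+|^2=\rho_+$. Since $w=e^{-i\Theta}f$, (\ref{fconv}) gives the asymptotics of $u$ with $\gamma=\min(\sigma,1/2000)$.

Finally, by Lemma \ref{energy}, the integral in
\be\lb{out}
A_+(t)=\Af(t)+\int_{t_*}^\infty U(t-s)\PP j(s)\dd s
\ee
converges in the energy norm, and $\|\nabla_{t,x}(A-A_+)(t)\|_2\les t^{-1/2+}$. Together with (\ref{vconv}), this proves (\ref{aconv}).
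\end{proof}

\appendix
\section{Infrared behavior of the field}

\begin{proof}[Proof of Theorem \ref{thm4}]
The symbol of $P_\nu$ equals $1$ where $|\xi|=\nu$. Hence (\ref{gbound}) and (\ref{gconv}) imply
\be\lb{ghat}
|\widehat g(s,\xi)|+|\widehat g_+(\xi)|\les\epsilon^2\la\xi\ra^{-1.47},\qquad|\widehat g(s,\xi)-\widehat g_+(\xi)|\les\epsilon^2s^{-1/3}.
\ee
Likewise, by (\ref{symlp}), the contribution of $\Af$ to $\alpha_+(k\omega)$ is $O(k^{\sigma-1})$. Since $\widehat j(s,\xi)=\widehat g(s,s\xi)$, formula (\ref{out}) gives
$$
k\,\alpha_+(k\omega)=O(k^\sigma)+ik\int_{t_*}^\infty e^{isk}\,\widehat{\PP g}(s,sk\omega)\dd s=O(k^\sigma)+i\int_{kt_*}^\infty e^{i\nu}\,\widehat{\PP g}(\nu/k,\nu\omega)\dd\nu.
$$
By (\ref{ghat}) and dominated convergence, as $k\to0$ this tends, uniformly in $\omega$, to the continuous function
\be\lb{idef}
\mc I(\omega)=i\int_0^\infty e^{i\nu}\,\widehat{\PP g_+}(\nu\omega)\dd\nu.
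\ee
Inserting $e^{-\eta\nu}$, integrating in $\nu$, and letting $\eta\to0^+$ turns (\ref{idef}) into (\ref{soft}).

We next prove the lower bound for $A$. On real functions, $\sin(\tau|\nabla|)$ is the real part of $ie^{-i\tau|\nabla|}$. So $a_+=\re G$, where
$$
\widehat G(k\omega)=\frac{ie^{-ik}}{k^2}\int_0^ke^{i\nu}\,\widehat{\PP g_+}(\nu\omega)\dd\nu.
$$
By (\ref{ghat}), this is $O(k^{-1})$ for $k\leq1$ and equals $e^{-ik}k^{-2}\big(\mc I(\omega)+O(k^{-0.47})\big)$ for $k\geq1$.

Suppose $\im\mc I\not\equiv0$ and choose a smooth $Z:S^2\to\R^3$ with $\int_{S^2}\im\mc I\cdot Z\dd\omega>0$. By stationary phase, for $k\geq1$
$$
\int_{S^2}e^{ik\omega\cdot\omega'}Z(\omega')\dd\omega'=\frac{2\pi}{ik}\big(e^{ik}Z(\omega)-e^{-ik}Z(-\omega)\big)+O(k^{-2}).
$$
Fourier inversion then gives, uniformly for $\Lambda\geq1$,
$$
\begin{aligned}
\int_{S^2}P_{\leq\Lambda}a_+\cdot Z\dd\omega'&=\re\frac1{4\pi^2i}\int_1^\infty\int_{S^2}\chi(k/\Lambda)\,\mc I(\omega)\cdot\big(Z(\omega)-e^{-2ik}Z(-\omega)\big)\dd\omega\,\frac{dk}k+O(1)\\
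&=\frac{\log\Lambda}{4\pi^2}\int_{S^2}\im\mc I\cdot Z\dd\omega+O(1).
\end{aligned}
$$
Take $\Lambda=t^\sigma$. By (\ref{vconv}), $\|P_{\leq\Lambda}(a(t)-a_+)\|_\infty\les\Lambda^{3/4}t^{-\sigma}\leq1$. Since $P_{\leq\Lambda}$ is uniformly bounded on $L^\infty$, it follows that $t\|A(t)\|_\infty=\|a(t)\|_\infty\geq c\log t$ for large $t$.

It remains to give an example. Let $\widehat\psi$ be a smooth bump function supported near $(1,1,0)$ and nonzero there. Take $t_*=1$, $A_0=A_1=0$, and $u_0=\eta\psi$, with $\eta\to0^+$.

On bounded time intervals $\|A\|_\infty+\|\phi\|_\infty\les\eta^2$ and $\|u\|_{H^1}\les\eta$. By Duhamel's formula, $\eta^{-1}u(t)\to e^{i(t-1)\Delta/2}\psi$ in $L^2$ for each $t$. The rescaled density of this free solution tends in $L^1$, as $t\to\infty$, to $\rho_\psi=(2\pi)^{-3}|\widehat\psi|^2$.

The convergence in (\ref{gconv}) is uniform in $\eta$ after division by $\eta^2$, so $\eta^{-2}\rho_+\to\rho_\psi$ in $L^1$. As $\eta^{-2}\la v\ra^6\rho_+$ is bounded in $L^2$, also $\eta^{-2}g_+\to v\rho_\psi$ in $L^1$. By (\ref{ghat}) we can pass to the limit in (\ref{idef}). At $\omega=(1,0,0)$, the second component of $\eta^{-2}\im\mc I$ therefore tends to
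$$
\pi\int_{\R^2}v_2\,\rho_\psi(1,v_2,v_3)\dd v_2\dd v_3>0.
$$
Thus $\im\mc I\not\equiv0$ for all sufficiently small $\eta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BecGol} M. Beceanu, M. Goldberg, \emph{Schr\"{o}dinger dispersive estimates for a scaling-critical class of potentials}, Comm. Math. Phys. 314 (2012), 471--481.

\bibitem{BecKwo} M. Beceanu, H.-K. Kwon, \emph{Decay estimates for Schr\"{o}dinger's equation with magnetic potentials in three dimensions}, arXiv:2411.11787.

\bibitem{BejTat} I. Bejenaru, D. Tataru, \emph{Global wellposedness in the energy space for the Maxwell--Schr\"{o}dinger system}, Comm. Math. Phys. 288 (2009), 145--198.

\bibitem{BloNor} F. Bloch, A. Nordsieck, \emph{Note on the radiation field of the electron}, Phys. Rev. 52 (1937), 54--59.

\bibitem{DaGaZh} P. D'Ancona, X. Gao, J. Zhang, \emph{$L^p$ bounds for wave operators with critical electromagnetic potentials}, arXiv:2609.07464.

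\bibitem{ErGoSc} M. B. Erdo\u{g}an, M. Goldberg, W. Schlag, \emph{Strichartz and smoothing estimates for Schr\"{o}dinger operators with almost critical magnetic potentials in three and higher dimensions}, Forum Math. 21 (2009), 687--722.

\bibitem{FaWaYa} A. Fang, Q. Wang, S. Yang, \emph{Global solution for massive Maxwell--Klein--Gordon equations with large Maxwell field}, Ann. PDE 7 (2021).

\bibitem{GinVel1} J. Ginibre, G. Velo, \emph{Long range scattering and modified wave operators for the Maxwell--Schr\"{o}dinger system I. The case of vanishing asymptotic magnetic field}, Comm. Math. Phys. 236 (2003), 395--448.

\bibitem{GinVel2} J. Ginibre, G. Velo, \emph{Long range scattering for the Maxwell--Schr\"{o}dinger system with large magnetic field data and small Schr\"{o}dinger data}, Publ. Res. Inst. Math. Sci. 42 (2006), 421--459.

\bibitem{GinVel3} J. Ginibre, G. Velo, \emph{Long range scattering and modified wave operators for the Maxwell--Schr\"{o}dinger system II. The general case}, Ann. Henri Poincar\'{e} 8 (2007), 917--994.

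\bibitem{GinVel4} J. Ginibre, G. Velo, \emph{Modified wave operators without loss of regularity for some long-range Hartree equations: I}, Ann. Henri Poincar\'{e} 15 (2014), 829--862.

\bibitem{GuNaSt} Y. Guo, K. Nakamitsu, W. Strauss, \emph{Global finite-energy solutions of the Maxwell--Schr\"{o}dinger system}, Comm. Math. Phys. 170 (1995), 181--196.

\bibitem{HayNau} N. Hayashi, P. I. Naumkin, \emph{Asymptotics for large time of solutions to the nonlinear Schr\"{o}dinger and Hartree equations}, Amer. J. Math. 120 (1998), 369--389.

\bibitem{HeIfSp} S. Herr, M. Ifrim, M. Spitz, \emph{Modified scattering for the three dimensional Maxwell--Dirac system}, preprint, 2024.

\bibitem{JoSoSo} J.-L. Journ\'{e}, A. Soffer, C. D. Sogge, \emph{Decay estimates for Schr\"{o}dinger operators}, Comm. Pure Appl. Math. 44 (1991), 573--604.

\bibitem{KatPus} J. Kato, F. Pusateri, \emph{A new proof of long-range scattering for critical nonlinear Schr\"{o}dinger equations}, Differential Integral Equations 24 (2011), 923--940.

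\bibitem{Kat} T. Kato, \emph{On nonlinear Schr\"{o}dinger equations}, Ann. Inst. H. Poincar\'{e} Phys. Th\'{e}or. 46 (1987), 113--129.

\bibitem{NahPon} J. Nahas, G. Ponce, \emph{On the persistent properties of solutions to semi-linear Schr\"{o}dinger equation}, Comm. Partial Differential Equations 34 (2009), 1208--1227.

\bibitem{NakTsu} K. Nakamitsu, M. Tsutsumi, \emph{The Cauchy problem for the coupled Maxwell--Schr\"{o}dinger equations}, J. Math. Phys. 27 (1986), 211--216.

\bibitem{NakWad} M. Nakamura, T. Wada, \emph{Global existence and uniqueness of solutions to the Maxwell--Schr\"{o}dinger equations}, Comm. Math. Phys. 276 (2007), 315--339.

\bibitem{Shi} A. Shimomura, \emph{Modified wave operators for Maxwell--Schr\"{o}dinger equations in three space dimensions}, Ann. Henri Poincar\'{e} 4 (2003), 661--683.

\bibitem{Tsu} Y. Tsutsumi, \emph{Global existence and asymptotic behavior of solutions for the Maxwell--Schr\"{o}dinger equations in three space dimensions}, Comm. Math. Phys. 151 (1993), 543--576.

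\bibitem{Wei} S. Weinberg, \emph{Infrared photons and gravitons}, Phys. Rev. 140 (1965), B516--B524.

\end{thebibliography}

\end{document}
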